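\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathbb X}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
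\newcommand{\cZ}{\mathcal Z}
\newcommand{\sH}{\mathsf H}
\newcommand{\sM}{\mathsf M}
\newcommand{\bx}{\mathbf x}
\newcommand{\tU}{\tilde\Upsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ind}{ind}

\begin{document}
\title{Parisi--Sourlas dimensional reduction for the $\Phi^4_3$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Parisi--Sourlas formula for the $\Phi^4_3$ measure, in finite volume, with no ultraviolet cutoff and for every coupling and mass. The measure is obtained by summing over the solutions of the renormalised elliptic $\Phi^4$ equation in five dimensions, with signs given by their Morse indices, and restricting them to a plane of codimension two. At small coupling $\lambda$, any single solution reproduces the measure up to an error $e^{-1/\lambda^2}$ in total variation. The main estimate bounds the expected number of solutions uniformly in the regularisation. It combines a pathwise change of variables, Gaussian isoperimetry and an area formula on partitions adapted to each solution.
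\end{abstract}

\tableofcontents

\section{Introduction and main results}

This article recovers the $\Phi^4_3$ measure from a singular elliptic equation in five dimensions. Formally, the equation is
\begin{equation}\label{eq:formal}
(1-\Delta)\phi+\lambda\phi^3-\infty\,\phi=\xi,\qquad (x,z)\in\R^2\times\T^3,
\end{equation}
where $\xi$ is a white noise. Parisi and Sourlas \cite{PS79} predicted that the trace $\phi(0)=\phi(0,\cdot)$ is described by the $\Phi^4$ measure $\nu$ in the three remaining variables. Their functional integral contains the Jacobian determinant of the equation, and not its modulus. The prediction therefore reads
\[
\E\sum_{\phi\text{ solves }\eqref{eq:formal}}(-1)^{\ind\phi}F(\phi(0))=\int F\,d\nu,
\]
where $\ind\phi$ is the number of negative eigenvalues of the linearised operator. Renormalisation destroys convexity, so uniqueness cannot be assumed, and even the integrability of the sum is in question.

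We prove this formula in the finite-volume setting of \cite{KLP84,ADG20}. There the interaction is switched off for large $|x|$, and an explicit weight compensates for the cutoff.

\begin{assumption}\label{ass}
We fix $\lambda>0$, $\mu\in\R$ and a non-increasing $\chi\in C_c^\infty([0,\infty))$ with $\chi(0)=1$. We set $g(s)=\lambda\chi(s)^4$.
\end{assumption}

Functions of $s$ are always evaluated at $s=|x|^2$. A dot denotes $\partial_s$, and a prime denotes the derivative in the field variable.

We regularise by discretising $z$. For $\eps\in\{2^{-N}:N\ge1\}$ let $\T^3_\eps=(\eps\mathbb Z/\mathbb Z)^3$ and $\Lambda_\eps=\R^2\times\T_\eps^3$, and let $\Lambda_0=\R^2\times\T^3$. Functions on $\Lambda_\eps$ are identified with functions on $\Lambda_0$ that are constant in $z$ on each lattice cell. Let $\xi_\eps$ be the average of $\xi$ over the cells, and let $\Delta$ act in $z$ as the nearest-neighbour Laplacian. We write
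\[
\cL=1-\Delta,\quad G=\cL^{-1},\quad C=G^2,\quad X_\eps=G\xi_\eps,\quad c_\eps=C(0),\quad b_\eps=18\int_{\Lambda_\eps}G(\bx)C(\bx)^2d\bx,
\]
identifying operators with their convolution kernels. The renormalised equation is
\begin{equation}\label{eq:main}
\cL\phi+V_\eps'(|x|^2,\phi)=\xi_\eps,\qquad V_\eps(s,y)=\tfrac14gy^4+\tfrac12\big(\mu g-3c_\eps g+b_\eps g^2\big)y^2 .
\end{equation}
Let $\cS_\eps$ be the set of all its solutions in $X_\eps+H^1(\Lambda_\eps)$. For $\phi\in\cS_\eps$, $\ind\phi$ is the number of negative eigenvalues of $H_\phi=\cL+V''_\eps(\phi)$.

The trace $X_\eps(0)$ is a lattice free field with covariance $(4\pi)^{-1}(1-\Delta_z)^{-1}$. Denoting its law by $\nu^0_\eps$, we define the probability measure and the weight
\[
\nu_\eps(d\varphi)=\frac1{\cZ_\eps}\exp\Big(-4\pi\int_{\T^3_\eps}V_\eps(0,\varphi)\Big)\nu^0_\eps(d\varphi),\qquad
\Upsilon_\eps(\phi)=\frac1{\cZ_\eps}\exp\Big(4\int_{\Lambda_\eps}\dot V_\eps(|x|^2,\phi)\Big).
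\]
The heat kernel representation gives $\partial_sC=-G/4$, hence $b_\eps=24\pi\int C(0,z)^3dz$. So $c_\eps$ and $b_\eps$ are the usual tadpole and sunset constants of the three-dimensional model. The weak limit $\nu$ of $\nu_\eps$ is the $\Phi^4_3$ measure.

\subsection{Main results}

Our first theorem identifies the continuum limit of the whole solution set and establishes the formula.

\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass}, there is a random, finite, non-empty set $\cS$ of distributions on $\Lambda_0$, determined by $\xi$, with the following properties. Each $\phi\in\cS$ has a trace $\phi(0)\in H^{-1}(\T^3)$, an index $\ind\phi\in\mathbb N$ and a weight $\Upsilon(\phi)\in(0,\infty)$.
\begin{enumerate}
\item With probability tending to one as $\eps\to0$, there is a bijection $\phi\mapsto\phi_\eps$ from $\cS$ to $\cS_\eps$ that preserves the index. It can be chosen so that $(\phi_\eps,\phi_\eps(0),\Upsilon_\eps(\phi_\eps))$ converges to $(\phi,\phi(0),\Upsilon(\phi))$ in probability in $\mathcal D'(\Lambda_0)\times H^{-1}(\T^3)\times\R$.
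\item One has $\E\sum_{\phi\in\cS}(1+\Upsilon(\phi)^2)<\infty$.
\item For every bounded measurable $F$ on $H^{-1}(\T^3)$,
\begin{equation}\label{eq:PS}
\E\sum_{\phi\in\cS}(-1)^{\ind\phi}\,\Upsilon(\phi)\,F(\phi(0))=\int F\,d\nu .
\end{equation}
\end{enumerate}
\end{theorem}

The second theorem concerns individual solutions.

\begin{theorem}\label{thm:weak}
Given $\mu$ and $\chi$, there is $\lambda_0>0$ such that the following holds for $\lambda\le\lambda_0$. The set $\cS$ is a singleton with probability at least $1-e^{-1/\lambda^2}$. Moreover, every random variable $\phi$ that almost surely belongs to $\cS$ satisfies
\[
\sup_{|F|\le1}\Big|\E\big[\Upsilon(\phi)F(\phi(0))\big]-\int F\,d\nu\Big|\le e^{-1/\lambda^2}.
\]
\end{theorem}

Both theorems are proved in Section~\ref{sec:proofs}.

\begin{remark}
Let us make the scope of these statements precise.
\begin{itemize}
\item The set $\cS$ also has a continuum description. It consists of the non-degenerate solutions of the limiting equation of Section~\ref{sec:limit}.
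\item The right-hand side of \eqref{eq:PS} does not depend on $\chi$. We do not remove $\chi$ from the left-hand side, and we do not claim that a single solution reproduces $\nu$ exactly.
\item The only input from constructive field theory is the stability bound recalled in Theorem~\ref{thm:UV}. It shows that a normalising constant does not vanish, and it is not needed for small $\lambda$.
\end{itemize}
\end{remark}

\subsection{Strategy of proof}

At fixed $\eps$, the formula follows from Gaussian integration by parts for small potentials and from analytic continuation in general. The difficulty is the limit $\eps\to0$. The potential $V_\eps$ is a double well of diverging depth, and an identity for a signed sum gives no bound on the number of its terms.

We first write $\phi=X+v+\psi u$. Here $X+v$ is an approximate solution and $\psi$ is an approximate ground state of the operator linearised around it. The equation for $u$ has no divergent coefficient. The cutoff $g$ breaks translation invariance, but $v$ and $\psi$ are built pathwise from stationary objects, so the constants $c_\eps$ and $b_\eps$ suffice. The logarithm of the weight is the derivative of a critical value with respect to the cutoff, and the same change of variables controls it.

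Next, by Borell's inequality, outside an event of probability $e^{-r^2/2}$ the noise is the sum of a well-behaved noise and a forcing of $L^2$ norm at most $r$. Such a forcing gives, roughly, $\int u^6\lesssim r^2$. The number of directions in which convexity can fail is then governed by $\int|u|^5\lesssim r^{5/3}$. We turn this into a bound $\exp(Cr^{1.9})$ on the number of solutions, averaged over a small perturbation of the forcing. The weight obeys the same bound, and the Gaussian tail absorbs both.

\subsection{Literature}

Dimensional reduction was observed in perturbation theory for random-field models \cite{AIM76} and explained through supersymmetry in \cite{PS79}. Non-uniqueness was soon recognised as an obstacle \cite{PS82}. The resulting prediction for the random-field Ising model is in fact false in three dimensions \cite{Imb85,BK88}. This does not conflict with \eqref{eq:PS}, which involves all critical points. For branched polymers, an exact reduction was proved by Brydges and Imbrie \cite{BI03}.

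Klein, Landau and Perez \cite{KLP84} treated the supersymmetric functional integral with an ultraviolet cutoff and introduced the weight. Albeverio, De Vecchi and Gubinelli \cite{ADG20} completed their argument and linked it to the elliptic equation, for the reduction from dimension two to dimension zero. Proposition~\ref{prop:lattice} is a variant of these results. We prove it because our potential is not of the product form $f(x)V(\phi)$. The closest earlier work is \cite{ADG21}, on the reduction from four to two dimensions. It covers the exponential interaction and, with a cutoff in $x$, some weak solutions of the polynomial models. See also \cite{BD21} for the sinh-Gordon model. In all these cases Wick ordering suffices.

Gubinelli and Hofmanov\'a \cite{GH19} constructed solutions of the elliptic $\Phi^4$ equation on $\R^4$ and $\R^5$ and recalled the reduction to $\Phi^4_2$ and $\Phi^4_3$ as a conjecture. To our knowledge, no form of the reduction to $\Phi^4_3$ was known.

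Several of our tools are borrowed. Paracontrolled calculus comes from \cite{GIP15}, and its use for $\Phi^4_3$ from \cite{CC18}. The stochastic estimates follow the method of \cite{MWX17}. The exponential transform is due to Hairer and Labb\'e \cite{HL15} and was applied to $\Phi^4_3$ by Jagannath and Perkowski \cite{JP23}. The pathwise construction of non-translation-invariant objects from stationary ones, with unchanged constants, is used for Anderson operators in \cite{FMM26}. Integrability through Borell's inequality \cite{Bor75} and Cameron--Martin shifts appears for rough paths in \cite{CLL13}. The adaptive partitions are those of Birman and Solomyak \cite{BS67}.

\subsection{Notations}

We often omit the index $\eps$. Outside Section~\ref{sec:lattice}, constants do not depend on $\eps$ and are uniform for bounded $\lambda$. The gradient $\nabla$ consists of derivatives in $x$ and, if $\eps>0$, forward difference quotients in $z$. The $L^2$ and $H^1$ norms are taken over $\Lambda_\eps$.

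\emph{Besov spaces.} The blocks $\Delta_j,S_j$ and the products $\prec,\circ$ are recalled in Appendix~\ref{app:para}. The norm of $\cC^\beta$ is $\sup_j2^{j\beta}\|\la x\ra^{-m}\Delta_jf\|_{L^\infty}$. We suppress $m$, since these exponents simply add in multilinear estimates. In particular, an expression with a compactly supported factor decays rapidly in $x$. We say that $f_\eps$ \emph{converges in $\cC^\beta$} if the norms are bounded and each block converges locally uniformly. We fix a small $\kappa>0$, and $\beta-$ stands for $\beta$ minus a fixed multiple of $\kappa$.

\emph{Dyadic spaces.} Fix an integer $\ell$ such that $\chi(|x|^2)$ is supported in $|x|<\ell$, and let $Q_0=[-\ell,\ell)^2\times\T^3$. The norms $\|\cdot\|_q$ and $\|\cdot\|_{W^{1,q}}$ are taken over $Q_0$. Let $\Pi_j$, $j\ge0$, average over the dyadic cubes of side $2^{-j}$ in $Q_0$. We fix $\alpha=0.52$ and $p=11/4$, and set
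\begin{gather*}
\|f\|_{\alpha,q}=\|f\|_q+\sup_j2^{\alpha j}\|f-\Pi_jf\|_q,\qquad [Z]=\sup_j2^{-0.51j}\|\Pi_jZ\|_\infty,\\
\|u\|_\cB=\|u\|_6+\|u\|_{\alpha,p},\qquad\|\zeta\|_\cT=\|\zeta\|_{L^2}+\|\zeta\|_{11/5}+\|\zeta\|_{\alpha,3/2}.
\end{gather*}
The Banach spaces $\cB$ (of functions on $Q_0$) and $\cT$ (of functions on $\Lambda_0$) do not depend on $\eps$. Their properties are collected in Lemma~\ref{lem:dyadic}.

\section{Deterministic analysis of the solutions}

Set $X_1=X$, $X_2=X^2-c$, $X_3=X^3-3cX$, $Y=3GX_2$ and $W=GX_3$. The \emph{enhanced noise} is
\[
\X_\eps=\big(X,\ X_2,\ X_3,\ X\circ W,\ 3X_2\circ Y-b,\ 3X_2\circ W-bX\big).
\]
Its components are measured in $\cC^{\beta-\kappa}$, with $m=1$ and $\beta=-\frac12,-1,-\frac32,0,0,-\frac12$ respectively. The following is proved in Section~\ref{sec:noise}.

\begin{proposition}\label{prop:noise}
All moments of $\|\X_\eps\|$ are bounded uniformly in $\eps$. There is $\X_0$ such that every sequence $\eps\to0$ has a subsequence along which $\X_\eps\to\X_0$ almost surely. Moreover, $X_\eps(0)\to X_0(0)$ in probability in $H^{-1}(\T^3)$, where $X_0=(1-\Delta)^{-1}\xi$.
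\end{proposition}

In this section we fix a realisation with $\|\X_\eps\|\le K$, and constants may depend on $K$. For $\eps>0$ we assume that $X_\eps$ is locally H\"older continuous with polynomial growth, which holds almost surely.

\subsection{The change of variables}\label{sec:change}

Let $\varrho=\lambda^{1/4}\chi$ and $\gamma=\varrho^2$, so that $g=\gamma^2$. The three lemmas below hold for any complex-valued $\varrho(x)$ in a bounded subset of $C_c^\infty(\{|x|<\ell\})$, all pairings being bilinear.

We call a quantity \emph{stable} if it is bounded in terms of $K$ and converges whenever $\X_\eps$ does. In this subsection, $f\in\cC^{\beta-}$ means that $f$ is stable in that space, and $f\equiv\tilde f$ means $f-\tilde f\in\cC^{-1/2-}$. Lemma~\ref{lem:para} is used throughout.

\begin{lemma}\label{lem:product}
Let $f=aW+f_1\prec Y+f_2$ with $a\in C_c^\infty(\R^2)$, $f_1\in\cC^{1/2-}$ and $f_2\in\cC^{3/2-}$. Then
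\[
3X_2f\equiv f\prec3X_2+b(aX+f_1),\qquad Xf\equiv0,\qquad Xf^2\equiv0 .
\]
If $a=0$, then also $3X_2\circ f-bf_1\in\cC^{0-}$.
\end{lemma}

\begin{proof}
We have $f\in\cC^{1/2-}$, so $X_2\prec f\equiv0$. Since $aW-a\prec W\in\cC^{3/2-}$, the commutator estimate shows that $3X_2\circ f$ equals $a(3X_2\circ W)+f_1(3X_2\circ Y)$ up to a stable term of positive regularity. This gives both claims on $X_2$. Likewise $X\circ f\in\cC^{0-}$, so $Xf\equiv0$. Finally $f^2=2f\prec f+f\circ f$ with $f\circ f\in\cC^{1-}$. Hence $X\circ f^2-2f(X\circ f)\in\cC^{1/2-}$, and $Xf^2\equiv0$.
\end{proof}

The energy and its gradient are
\[
\cH(f)=\tfrac12\la f,\cL f\ra+\int V(X+f),\qquad
\cR(f)=\cL f+g(X_3+3X_2f+3Xf^2+f^3)+(\mu g+bg^2)(X+f).
\]
We define $v$ and $\psi$ by
\begin{equation}\label{eq:v}
\tilde v=-\gamma W-\tilde v\prec(gY),\qquad v=\gamma\tilde v,\qquad\psi=e^{-gY}.
\end{equation}
The first equation is a recursion over scales. Indeed, $S_{j-3}$ annihilates $S_{i-3}\tilde v\,\Delta_i(gY)$ for $i\ge j$. Thus $S_{j-3}\tilde v$ is determined by the previous scales, and $m_j=\|S_{j-3}\tilde v\|_{L^\infty}$ satisfies $m_j\lesssim1+\sum_{i<j}2^{-i/2}m_i$. By Gr\"onwall's lemma $m_j$ is bounded. It follows that $\tilde v\prec(gY)\in\cC^{1-}$, that $\tilde v\in\cC^{1/2-}$, and that
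\begin{equation}\label{eq:vpara}
v+gW+(gv)\prec Y\in\cC^{3/2-}.
\end{equation}
Also $\psi\in\cC^{1-}$, and $|\psi|$ is bounded above and below.

\begin{lemma}\label{lem:coeff}
There are $Z_0,Z_1,Z_2\in\cC^{-1/2-}$ with
\[
Z_0=\psi\cR(v),\qquad\gamma Z_1=\psi\big(-\Delta+V''(X+v)\big)\psi,\qquad Z_2=3\psi^3(X+v).
\]
\end{lemma}

\begin{proof}
Multiplication by $\psi$ preserves $\cC^{-1/2-}$, which settles $Z_2$. By \eqref{eq:vpara} and Lemma~\ref{lem:product},
\[
\cL v\equiv-gX_3-(gv)\prec3X_2,\qquad3gX_2v\equiv(gv)\prec3X_2-bg^2(X+v),\qquad Xv\equiv Xv^2\equiv0.
\]
Hence $\cR(v)\equiv0$.

For $Z_1$, let $\Gamma(f)=\frac12\Delta f^2-f\Delta f$. This is a weighted sum of squares of first derivatives and difference quotients. Expanding the exponential in the lattice directions gives $-\Delta\psi/\psi=\Delta(gY)-\Gamma(gY)+\mathfrak e$ with $|\mathfrak e|\lesssim\eps^{1/2}|g|$. Since $\Delta Y=Y-3X_2$, we obtain
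\begin{align*}
\psi^{-2}\gamma Z_1={}&-g^2(\Gamma(Y)-b)+2\nabla g\cdot\nabla Y+(g+\Delta g)Y-g\nabla g\cdot\nabla Y^2-(\nabla g\cdot\nabla g)Y^2\\
&+6gXv+3gv^2+\mu g+\mathfrak e .
\end{align*}
As $g=\varrho^4$, each coefficient is $\gamma$ times a polynomial in $\varrho$ and its derivatives. It remains to show that $\Gamma(Y)-b\in\cC^{0-}$. The non-resonant part of $\Gamma(Y)$ consists of paraproducts of elements of $\cC^{0-}$. Its resonant part is $\frac12\Delta(Y\circ Y)-Y\circ Y+3X_2\circ Y$, and $Y\circ Y\in\cC^{2-}$.
\end{proof}

The energy $\cH(v)$ diverges, but only through a polynomial of the noise.

\begin{lemma}\label{lem:energy}
Let $v_1=-gW$ and $\cP=\cH(v_1)-\frac b2\int g^2v_1^2$. Then $\cH(v)-\cP$ is stable. Moreover $\delta\cP/\delta X\in\cC^{-3/2-}$, with rapid decay in $x$ and a bound polynomial in $K$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:product}, $A:=\cR(v_1)-bg^2v_1\equiv(gv_1)\prec3X_2$. Let $w=v-v_1\in\cC^{1-}$. The Euler--Maclaurin formula for the quartic polynomial $\tau\mapsto\cH(v_1+\tau w)$ gives
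\[
\cH(v)-\cH(v_1)=\tfrac12\la\cR(v)+\cR(v_1),w\ra-\tfrac14\int g(2X+v+v_1)w^3 .
\]
The last integral and $\la\cR(v),w\ra$ are stable. By \eqref{eq:vpara} and Lemma~\ref{lem:product}, $3X_2\circ w+bgv\in\cC^{0-}$. Therefore, up to stable terms,
\[
\la A,w\ra=\int\big((gv_1)\prec3X_2\big)\circ w=\int gv_1(3X_2\circ w)=-b\int g^2v_1v .
\]
So $\la\cR(v_1),w\ra+b\int g^2v_1^2$ is stable, which is the first claim.

By the chain rule,
\[
\frac{\delta\cP}{\delta X}=V'(X+v_1)-3X_2\,G(gA)=A-\cL v_1-\big(3X_2\,G(gA)-bg^2v_1\big).
\]
We have $G(gA)-(g^2v_1)\prec Y\in\cC^{3/2-}$, so the bracket lies in $\cC^{-1-}$ by Lemma~\ref{lem:product}. These estimates are multilinear, and every term contains a factor built from $g$.
\end{proof}

Let $L$ be the operator with form
\[
\la Lu,\zeta\ra=\int\sum_{i=1}^5a_i\nabla_iu\nabla_i\zeta+\psi^2u\zeta ,
\]
where $a_i=\psi^2$ in continuous directions and $a_i=\psi\,\psi(\cdot+\eps e_i)$ in lattice directions. Then $\psi\cL(\psi u)=Lu-u\psi\Delta\psi$ exactly. Thus, for $h\in L^2(\Lambda_\eps)$, the field $\phi=X+v+\psi u$ solves \eqref{eq:main} with noise $\xi_\eps+h$ if and only if $u\in H^1$ solves
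\begin{equation}\label{eq:u}
Lu+N(u)=\psi h,\qquad N(u)=Z_0+Z_1\gamma u+Z_2gu^2+g\psi^4u^3 .
\end{equation}
For $\eps>0$, solutions are bounded by two-dimensional elliptic regularity. At the level of energies,
\[
\cH(v+\psi u)=\cH(v)+\cJ(u),\qquad\cJ(u)=\tfrac12\la Lu,u\ra+\int Z_0u+\tfrac12Z_1\gamma u^2+\tfrac13Z_2gu^3+\tfrac14g\psi^4u^4 .
\]

To express the weight, replace $\varrho$ by $\varrho+t\dot\varrho$ with $t\in\mathbb C$, $|t|\le1$. We extend the dot to mean $\partial_t$ at $t=0$, which agrees with $\partial_s$ on $\gamma$, $g$ and $V$. All objects are holomorphic in $t$. By Cauchy's formula, $\dot v$, $\dot\psi$, $\dot Z_k$ and $\partial_t(\cH(v)-\cP)$ are stable in the same spaces as before. Define
\begin{equation}\label{eq:theta}
\mathfrak p_\eps(\lambda)=4\E\dot\cP,\qquad\theta_\eps=4\,\partial_t\big(\cH(v)\big)\big|_{t=0}-\mathfrak p_\eps(\lambda),\qquad
\tU(\phi)=\exp\Big(4\int\dot V(\phi)-\mathfrak p_\eps(\lambda)\Big).
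\end{equation}
Here $\mathfrak p_\eps$ is a deterministic polynomial of degree at most five. Now differentiate $\cH(v+\psi u)-\la h,v+\psi u\ra$ in $t$, with $u$ fixed. If $u$ solves \eqref{eq:u}, then $v+\psi u$ is a critical point and the derivative equals $\int\dot V(\phi)$. Hence
\begin{equation}\label{eq:weight}
\log\tU(\phi)=\theta_\eps+4\dot\cJ(u)-4\la h,\dot v+\dot\psi u\ra .
\end{equation}
By Lemma~\ref{lem:para}(5), the $Z_k$, the $\dot Z_k$ and their products with smooth cutoffs are stable for the norm $[\,\cdot\,]$.

\subsection{A priori estimates}

\begin{lemma}\label{lem:linear}
Let $\eps\ge0$ and $F\in\cT^*$. If $u\in H^1$ solves $Lu+\mathsf qu=F$ with $\mathsf q\ge0$ bounded, then $\|u\|_{H^1}+\|u\|_{20/3}\lesssim\|F\|_{\cT^*}$, uniformly in $\mathsf q$.
\end{lemma}

\begin{proof}
The $H^1$ bound holds because $H^1\subset\cT$. Let $\omega=u(|u|\wedge R)$ and $\zeta=u(|u|\wedge R)^2$. As functions of $u$ they satisfy $(d\omega/du)^2\le\frac43d\zeta/du$. Hence $\|\omega\|_{H^1}^2\lesssim\la Lu,\zeta\ra\le\|F\|_{\cT^*}\|\zeta\|_\cT$, using Cauchy--Schwarz on lattice edges. Next, $|\zeta|\le|\omega|^{3/2}$ and $|d\zeta/d\omega|\le\frac32|\omega|^{1/2}$. The latter gives $\|\nabla\zeta\|_{3/2}\lesssim\|\omega\|_3^{1/2}\|\nabla\omega\|_2$. The embedding $H^1\subset L^{10/3}$ now yields $\|\zeta\|_\cT\lesssim\|\omega\|_{H^1}^{3/2}$. So $\|\omega\|_{10/3}\lesssim\|F\|_{\cT^*}^2$, and we let $R\to\infty$.
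\end{proof}

Until the end of Section~\ref{sec:count}, we take $\eps>0$, $r\ge1$ and $\|h\|_{L^2}\le r$. For a solution $u$ of \eqref{eq:u} we write $U=\gamma u$.

\begin{lemma}\label{lem:apriori}
With $\bar r=1+\lambda^{1/2}r$, every solution satisfies
\begin{gather*}
\|u\|_{H^1}^2+\int gu^4\lesssim r^2,\qquad\|U\|_6\lesssim\bar r^{1/3},\qquad\|U\|_\cB\lesssim\bar r^{\,0.68},\\
\int\gamma u^2\lesssim r^{4/3},\qquad\int\gamma|\nabla u|^2\lesssim r^{5/3}.
\end{gather*}
Moreover, $u$ lies in a compact subset of $\cB$ that depends on $K$ and $r$ but not on $\eps$.
\end{lemma}

\begin{proof}
A non-negative $f\in C_c^\infty(\R^2)$ satisfies $|\nabla f|^2\lesssim\|f\|_{C^2}f$. So, for such $f$ supported in $|x|<\ell$,
\begin{equation}\label{eq:cubic}
\|fu^3\|_{W^{1,1}}\lesssim\Big(\int fu^4\Big)^{1/2}\|u\|_{H^1},\qquad|\la Z,fu^3\ra|\lesssim[Z]\Big(\int fu^4\Big)^{(3-\alpha)/4}\|u\|_{H^1}^\alpha ,
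\end{equation}
where the second bound uses \eqref{eq:pair}. Let $A=\|u\|_{H^1}^2+\int gu^4$. Testing \eqref{eq:u} with $u$ and using \eqref{eq:pair} and \eqref{eq:cubic}, we get
\[
A\lesssim rA^{1/2}+A^{(1+\alpha)/2}+A^{(3+\alpha)/4}.
\]
Hence $A\lesssim r^2$ and $\|U\|_{H^1}\lesssim\bar r$.

Next let $B=\|U|U|\|_{H^1}^2+\int U^6$ and test with $\gamma U^3$. We have
\[
\nabla_iu\,\nabla_i(\gamma U^3)=\nabla_iU\,\nabla_iU^3+U^3\nabla_i\gamma\,\nabla_iu-u\nabla_i\gamma\,\nabla_iU^3 .
\]
The first term, the mass term and the cubic term together control $B$. The second term and the forcing contribute $O(\bar rB^{1/2})$. Since $|\nabla\gamma|^2\lesssim\lambda^{1/2}\gamma$, we have $\|uU\nabla\gamma\|_2^2\lesssim\lambda^{1/2}\int|u||U|^3\lesssim\bar rB^{1/2}$. So the third term contributes $O(\bar r^{1/2}B^{3/4})$. The remaining terms are $\la Z_k,\gamma U^{k+3}\ra$ for $k=0,1,2$, where
\[
\|U^{k+3}\|_1\lesssim(1+B)^{5/6},\qquad\|U^{k+3}\|_{W^{1,1}}\lesssim1+B .
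\]
By \eqref{eq:pair} they are sublinear in $B$. Thus $B\lesssim\bar r^2$. Interpolating between $L^6$ and $H^1$ gives the bound in $\cB$, because $\alpha+(1-\alpha)/3=0.68$.

It follows that $\int\gamma u^2\le\|U\|_2\|u\|_2\lesssim r^{4/3}$, so $\|u\nabla\gamma\|_2\lesssim r^{2/3}$. Testing with $U$ now gives
\[
\int\gamma|\nabla u|^2\lesssim\|u\nabla\gamma\|_2\|\nabla u\|_2+r\|U\|_2+\sum_{k=1}^3\|U^k\|_{W^{1,1}}\lesssim r^{5/3}.
\]
Finally, apply Lemma~\ref{lem:linear} with $\mathsf q=g\psi^4u^2$ and $F=\psi h-Z_0-Z_1U-Z_2U^2$. Lemma~\ref{lem:dyadic}(3) bounds $F$ in $\cT^*$, and Lemma~\ref{lem:dyadic}(5) gives compactness.
\end{proof}

\begin{lemma}\label{lem:weight}
Every solution satisfies $\log\tU(\phi)\le\theta_\eps+Cr^{1.9}$. If $h=0$, then also $\log\tU(\phi)\ge\theta_\eps-C$.
\end{lemma}

\begin{proof}
We go through the terms of \eqref{eq:weight}. Since $\dot\psi=-\dot gY\psi$, we have $|\dot\psi|+|\dot a_i|\lesssim\gamma$. So the terms containing $\dot L$, $\dot Z_0$ or $h$ are $O(r^{5/3})$.

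The functions $\gamma u^2$, $\dot\gamma u^2$ and $gu^3=U^2u$ have $L^1$ norm $O(r^{5/3})$, where we use $|\dot\gamma|\lesssim\gamma^{1/2}$. Their $W^{1,1}$ norms are $O(r^2)$. By \eqref{eq:pair}, their pairings with $\dot Z_1$, $Z_1$ and $\dot Z_2$ are $O(r^{1.84})$.

Let $A=\int|\dot g|u^4$ and recall that $\dot g\le0$. Separating the regions $|gY|\le\frac18$ and $|gY|>\frac18$, we bound the quartic term by
\[
\int\dot g\psi^4(1-4gY)u^4\le-c_0A+C\int U^4
\]
with $c_0>0$. The last remaining term is a multiple of $\la Z_2,\dot gu^3\ra$. By \eqref{eq:cubic} and Young's inequality, it is at most a small multiple of $A$ plus $Cr^{4\alpha/(1+\alpha)}$. This proves the upper bound. If $h=0$, then $u$ is bounded in $H^1\cap\cB$, and so is every term of $\dot\cJ(u)$.
\end{proof}

\subsection{Counting the solutions}\label{sec:count}

If $u,u'$ solve \eqref{eq:u} with forcings $h,h'$, then $\sH_{u,u'}(u-u')=\psi(h-h')$, where
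\[
\sH_{u,u'}=L+\cW_{u,u'},\qquad\cW_{u,u'}=\gamma Z_1+\gamma Z_2(U+U')+\psi^4(U^2+UU'+U'^2).
\]
Note that $\sH_{u,u}=\psi H_\phi\psi$. Let $\sigma(u)$ be the distance from $0$ to the spectrum of $H_\phi$ on $L^2$. The essential spectrum of $H_\phi$ lies in $[1,\infty)$.

\begin{lemma}\label{lem:unique}
If $\lambda$ is small enough and $r=\lambda^{-1.1}$, then \eqref{eq:u} has exactly one solution. It is non-degenerate and has index zero.
\end{lemma}

\begin{proof}
For any $\lambda$, a solution is obtained by minimising $\cH-\la h,\cdot\ra$ on $H^1$. We have $[\gamma Z_k]\lesssim\lambda^{1/2}$. By Lemmas~\ref{lem:dyadic}(4) and~\ref{lem:apriori}, the first two terms of $\cW_{u,u'}$ have norm $O(\lambda^{1/2}\bar r^{\,0.68})=O(\lambda^{0.09})$ as forms on $H^1$. The third is non-negative. Hence $\sH_{u,u'}$ is coercive for all solutions $u,u'$.
\end{proof}

A \emph{box of level $j$} is a dyadic subset of $Q_0$ with sides $2^{-j}$ in $x$ and $2^{-j}\vee\eps$ in $z$. On lattice functions, $\Pi_j$ averages over these boxes. We fix an orthonormal Haar basis. It consists of the indicators of the boxes of level $0$ and, for each box, a basis of the mean-zero functions that are supported in it and constant on its children.

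\begin{proposition}\label{prop:count}
There is a symmetric random variable $\eta\in L^2(\Lambda_\eps)$ with $\|\eta\|_{L^2}\le1$, whose law depends on $K$, $r$ and $\eps$ but not on the realisation, such that the following holds. Let $\|h\|_{L^2}\le r-1$, and let $\mathcal U$ be the set of solutions of \eqref{eq:u} with forcing $h+\eta$. Then, for $0<\delta<1$,
\[
\E_\eta\#\mathcal U\le\exp(Cr^{1.9}),\qquad\E_\eta\#\{u\in\mathcal U:\sigma(u)\le\delta\}\le C_r\delta .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the partition of a solution.} Let $\sM=\sM[U]$ be the function of Lemma~\ref{lem:dyadic}(4). By Lemma~\ref{lem:apriori}, $\|\sM\|_p\lesssim A:=r^{0.68}$. Write $(f)_Q$ for the average of $f$ on $Q$, and let $\delta_0$ be a small constant. Starting from level $0$, subdivide a box $Q$ of level $j$ whenever $(\sM^p)_Q^{1/p}>\delta_04^j$.

A subdivided box has $\int_Q\sM^p\gtrsim2^{(2p-5)j}=2^{j/2}$. So at most $C\min(2^{5j},A^p2^{-j/2})$ boxes of level $j$ are subdivided. The procedure therefore ends with a partition $\mathcal Q(u)$ into at most $n$ boxes, of levels at most $J$, where
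\[
n\le CA^{5/2}=Cr^{1.7},\qquad2^J\le Cr^C .
\]
These partitions are encoded by trees of bounded degree, so there are at most $C^n$ of them.

Let $D\lesssim2^{5J}$ be the number of Haar functions that are constant on the boxes of level $J$. We let $\eta$ have independent coefficients on these functions, uniform on $[-D^{-1/2},D^{-1/2}]$.

\emph{Step 2: coercivity.} Fix a partition $\mathcal Q$. Let $\cF$ be the span of the indicators of its boxes, and let $\Pi$ be the orthogonal projection onto $\cF$. The space $\cF$ is spanned by some of the $D$ Haar functions. Below, $M$ denotes quantities of the form $Cr^C$.

Suppose $\mathcal Q(u)=\mathcal Q$, and let $Q\in\mathcal Q$ have level $j$. Since $2p/(p-1)=22/7<10/3$, the H\"older and Sobolev--Poincar\'e inequalities give
\[
(\sM w^2)_Q\le\delta_04^j\big(|w|^{22/7}\big)_Q^{7/11}\lesssim\delta_0\big((|\nabla w|^2)_Q+4^j(\psi w)_Q^2\big).
\]
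We may use the weighted mean because $\psi$ is bounded above and below. Sum over $Q$, apply Lemma~\ref{lem:dyadic}(4), and fix $\delta_0$ small. Whenever $\mathcal Q(u)=\mathcal Q(u')=\mathcal Q$, we obtain
\begin{equation}\label{eq:garding}
c_0\|w\|_{H^1}^2-M\|\Pi(\psi w)\|_2^2\le\la\sH_{u,u'}w,w\ra\le M\|w\|_{H^1}^2 .
\end{equation}

\emph{Step 3: a Lipschitz graph.} Condition on $(1-\Pi)\eta$. Then $a=\Pi\eta$ has density at most $D^{n/2}$ on $\cF$. Consider all pairs $(u,a)$ such that $a$ is in the support of this density, $u$ is a corresponding solution and $\mathcal Q(u)=\mathcal Q$. Set $y=\Pi(\psi u)$, so that $\|y\|_2\lesssim r$. For two such pairs, $w=u-u'$ solves $\sH_{u,u'}w=\psi(a-a')$. Testing with $w$ gives
\[
c_0\|w\|_{H^1}^2\le M\|y-y'\|_2^2+\|a-a'\|_2\|y-y'\|_2 .
\]
For $Q\in\mathcal Q$ choose a function $0\le\beta_Q\le1_Q$ on $\Lambda_\eps$ with $(\beta_Q)_Q\gtrsim1$ and $\|\beta_Q\|_{H^1}\lesssim2^J|Q|^{1/2}$. Testing with $(a-a')\sum_Q\beta_Q$ gives $\|a-a'\|_2\le M\|w\|_{H^1}$. Together,
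\begin{equation}\label{eq:lip}
\|u-u'\|_{H^1}+\|a-a'\|_2\le M\|y-y'\|_2 .
\end{equation}
So $y$ determines the pair, and $a=\Phi(y)$ for an $M$-Lipschitz map $\Phi$, which we extend to $\cF$. Let $S$ be the set of values of $y$. By the area formula, the conditional expected number of solutions with partition $\mathcal Q$ is at most
\begin{equation}\label{eq:area}
D^{n/2}\int_S|\det D\Phi(y)|\,dy\le M^n .
\end{equation}
Summing over $\mathcal Q$ proves the first bound.

\emph{Step 4: almost degenerate solutions.} We may assume that $\delta$ is small. Let $S_\delta\subset S$ correspond to $\sigma(u)\le\delta$. Let $y$ be a density point of $S_\delta$ at which $\Phi$ is differentiable. There are $\tau$ and $w$ with $|\tau|\le\delta$, $\|w\|_{H^1}=1$ and $\sH_{u,u}w=\tau\psi^2w$. By \eqref{eq:garding}, $\|\Pi(\psi w)\|_2\ge1/M$.

As $y'\to y$ in $S_\delta$, we have $u'\to u$ in $H^1$. Since $\eps>0$ is fixed, $\cW_{u,u'}\to\cW_{u,u}$ as forms on $H^1$. Hence
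\[
|\la\Phi(y')-\Phi(y),\Pi(\psi w)\ra|=|\la u'-u,\sH_{u,u'}w\ra|\le M(\delta+o(1))\|y'-y\|_2 .
\]
At a density point, $y'$ can approach $y$ asymptotically along any direction. So $D\Phi(y)$ has a singular value at most $M\delta$, and $|\det D\Phi|\le C_r\delta$ almost everywhere on $S_\delta$. We conclude as in \eqref{eq:area}.
\end{proof}

\begin{lemma}\label{lem:separated}
If $\sigma(u)>\delta$ with $0<\delta<1$, then $\|\sH_{u,u}^{-1}\|_{H^{-1}\to H^1}\le C_r/\delta$. For a given forcing, there are at most $C_{r,\delta}$ such solutions.
\end{lemma}

\begin{proof}
The inverse has norm $O(1/\delta)$ on $L^2$. By \eqref{eq:garding}, $\sH_{u,u}+M\psi^2$ is coercive on $H^1$. Two applications of the resolvent identity give the first claim. By Lemma~\ref{lem:dyadic}(4) and H\"older's inequality, $\cW_{u,u'}-\cW_{u,u}$ has norm at most $C_r\|u-u'\|_\cB$ as a form on $H^1$. So $\sH_{u,u'}$ is invertible when $\|u-u'\|_\cB\le\delta/C_r$, and there is no other solution at that distance from $u$. The compactness in Lemma~\ref{lem:apriori} concludes the proof.
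\end{proof}

\subsection{The continuum equation}\label{sec:limit}

Let $h=0$, and suppose that $\X_\eps\to\X_0$ along a sequence. The limits of the coefficients define $L_0$, $N_0$ and $\dot\cJ_0$, and hence equation \eqref{eq:u} on $\Lambda_0$. For every $\eps\ge0$, the solutions in $H^1\cap\cB$ correspond, by restriction to $Q_0$, to the fixed points of
\[
\cK_\eps=-L_\eps^{-1}N_\eps:\cB\to\cB .
\]
Here $N_\eps$ maps $\cB$ to $\cT^*$ by Lemma~\ref{lem:dyadic}(3). By Lemmas~\ref{lem:linear} and~\ref{lem:dyadic}(5), all the $L_\eps^{-1}$ map the unit ball of $\cT^*$ into one compact subset of $\cB$.

The derivative $D\cK_\eps(u)=-L_\eps^{-1}\cW_{u,u}$ is compact, takes values in $H^1$ and is symmetric for the form of $L_\eps$. So its non-zero eigenvalues are real and semisimple. For $\eps>0$, the Birman--Schwinger principle says that $H_\phi$ is invertible exactly when $1$ is not an eigenvalue, and that $\ind\phi$ is the number of eigenvalues larger than $1$. For $\eps=0$ we take these as the definitions of \emph{non-degeneracy} and of the \emph{index}.

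\begin{proposition}\label{prop:limit}
The following statements hold.
\begin{enumerate}
\item Each non-degenerate solution $u$ on $\Lambda_0$ has a neighbourhood in $\cB$ that contains exactly one lattice solution $u_\eps$ for small $\eps$. This solution has the same index, and $u_\eps\to u$.
\item Every sequence of lattice solutions with $\eps\to0$ and $\inf\sigma(u_\eps)>0$ has a subsequence converging in $\cB$ to a non-degenerate solution.
\item If solutions $u_\eps$ converge to $u$ in $\cB$, then $u_\eps\to u$ in $L^2$, $\dot\cJ_\eps(u_\eps)\to\dot\cJ_0(u)$, and $u_\eps(0)\to u(0)$ in $L^2(\T^3)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that $L_\eps^{-1}\to L_0^{-1}$ in norm from $\cT^*$ to $\cB$. Let $F_\eps$ be bounded in $\cT^*$. Along a subsequence, $L_\eps^{-1}F_\eps$ and $L_0^{-1}F_\eps$ converge to some $f,f'\in H^1(\Lambda_0)$, strongly in $\cB$ and weakly in $L^2$ together with their gradients. If $\zeta\in C_c^\infty(\Lambda_0)$, its cell average $\zeta_\eps$ converges to $\zeta$ in $\cT$, and $\nabla\zeta_\eps\to\nabla\zeta$ in $L^2$. Hence $\la L_0(f-f'),\zeta\ra=\lim\la F_\eps,\zeta_\eps-\zeta\ra=0$, so $f=f'$.

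Thus the coefficients of the cubic polynomial $\cK_\eps$ converge in norm. Item 1 follows from the inverse function theorem and the continuity of the spectrum of compact operators. In item 2, Lemma~\ref{lem:apriori} provides a limit point, which is a solution. If it were degenerate, $D\cK_\eps(u_\eps)$ would have eigenvalues $\tau_\eps\to1$. The eigenvectors satisfy $\sH_{u_\eps,u_\eps}w=(1-\tau_\eps)L_\eps w$, which contradicts Lemma~\ref{lem:separated}.

For item 3, $u_\eps$ and $\nabla u_\eps$ converge weakly as above. Also $\la L_\eps u_\eps,u_\eps\ra=-\la N_\eps(u_\eps),u_\eps\ra$ converges to $\la L_0u,u\ra$. So both converge strongly in $L^2$. With Lemma~\ref{lem:dyadic}(3), this gives the convergence of $\dot\cJ_\eps(u_\eps)$.

For the trace, let $T$ be the translation by $x'\in\R^2$, $|x'|\le1$, and let $w=Tu_\eps-u_\eps$. Subtract the equation from its translate and test with $w$. The H\"older continuity of $\psi$ gives
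\[
\|w\|_{H^1}^2\lesssim|x'|^{1/2}\|w\|_{H^1}+\|T^{-1}w-w\|_\cT\lesssim|x'|^{1-\alpha}\|w\|_{H^1},
\]
because $\|\zeta\|_\cT\lesssim\|\zeta\|_{L^2}^{1-\alpha}\|\zeta\|_{H^1}^\alpha$. So $u_\eps$ is bounded in $H^{5/4}(\R^2;L^2(\T^3))\subset C^{1/4}(\R^2;L^2(\T^3))$. Together with the convergence in $L^2$, this gives the convergence of the traces.
\end{proof}

\section{Probabilistic analysis and renormalisation}

\subsection{The enhanced noise}\label{sec:noise}

\begin{proof}[Proof of Proposition~\ref{prop:noise}]
Let $\la k\ra^2$ be the symbol of $\cL$ on the dual group of $\Lambda_\eps$. It satisfies $\la k+k'\ra\le\la k\ra+\la k'\ra$, and the set $\{\la k\ra\le R\}$ has measure $O(R^5)$. Each component of $\X_\eps$ is stationary and lies in a finite sum of Wiener chaoses. By hypercontractivity and Bernstein's inequality, a spectral density $O(\la k\ra^{-2\beta-5})$ gives all moments of the $\cC^{\beta'}$ norm for $\beta'<\beta$.

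The spectral density of $X_n$ is a multiple of $\mathsf s_n$, the $n$-fold convolution power of $\la k\ra^{-4}$. Splitting the integrals into dyadic shells gives $\mathsf s_n(k)\lesssim\la k\ra^{n-5}$ for $1\le n\le3$. This settles the first three components. Let $\mathsf s_0$ be the Dirac mass.

The other components come from $X_i\circ GX_j$ with $(i,j)=(1,3),(2,2),(2,3)$. Let $\mathsf r$ be the symbol of $\circ$. It is bounded, and $\mathsf r(k_1,k_2)=0$ unless $\la k_1\ra\asymp\la k_2\ra\gtrsim\la k_1+k_2\ra$. In Wick's formula, the term with $l$ contractions has spectral density bounded by a constant times
\[
\int_{k_1+k_2=k}\mathsf s_{i-l}(k_1)\mathsf s_{j-l}(k_2)|\mathsf m_l|^2,\qquad
\mathsf m_l=\int\mathsf s_l(q)\,\mathsf r(k_1+q,k_2-q)\la k_2-q\ra^{-2}dq .
\]
For $l=0$, this is at most $C\int_{\la k_1\ra\gtrsim\la k\ra}\la k_1\ra^{i+j-14}dk_1\lesssim\la k\ra^{i+j-9}$. For $l=1$,
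\[
|\mathsf m_1|\lesssim\int\la q\ra^{-4}\big(\la k_2-q\ra+\la k\ra\big)^{-2}dq\lesssim\la k\ra^{-1},
\]
so the density is $O(\la k\ra^{-2}\mathsf s_{i+j-2}(k))=O(\la k\ra^{i+j-9})$. These are the required bounds.

The case $l=2$ occurs only for $i=2$, and then $k_1=0$ and $k_2=k$. In both $3X_2\circ Y$ and $3X_2\circ W$ its combinatorial factor is $18$. Since $b=18\int\mathsf s_2(q)\la q\ra^{-2}dq$, the counterterm replaces $\mathsf m_2$ by
\[
\int\mathsf s_2(q)\big(\mathsf r(q,k-q)\la k-q\ra^{-2}-\la q\ra^{-2}\big)dq .
\]
For $\la q\ra\ge C\la k\ra$ we have $\mathsf r=1$, and the bracket is $O(\la k\ra\la q\ra^{-3})$. Elsewhere the bracket is $O(\la q\ra^{-2})$. So the integral is $O(\log(1+\la k\ra))$, which suffices.

For convergence, restrict the uncontracted copies of $X$ to frequencies at most $R$. The restricted blocks converge, because the Fourier modes of $\xi_\eps$ in $z$ converge and the multipliers converge by dominated convergence. The estimates above survive a small increase of the exponent $-4$, at the price of a small loss of regularity. So the restriction changes $\X_\eps$ by a negative power of $R$ in every moment, uniformly in $\eps$. By the same spare regularity, and spare decay in the weight, the norms converge in probability as well. Almost sure convergence along subsequences follows.

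Finally, the Fourier coefficients of $X_\eps(0)$ converge in mean square, and $\E\|X_\eps(0)\|_{H^{-3/4}}^2$ is bounded. This gives the last claim.
\end{proof}

\begin{lemma}\label{lem:theta}
The variables $\theta_\eps$ converge in probability. They are tight, uniformly for bounded $\lambda$.
\end{lemma}

\begin{proof}
The Malliavin derivative of $\cP$ is $G\,\delta\cP/\delta X$. By Lemma~\ref{lem:energy} and Proposition~\ref{prop:noise}, it is bounded and convergent in $L^2(\PP;L^2(\Lambda_0))$. By the Gaussian Poincar\'e inequality, $\cP-\E\cP$ is bounded and Cauchy in $L^2(\PP)$. The same holds for $\dot\cP$, because $\cP$ is a polynomial of bounded degree in $t$. The difference $\theta_\eps-4(\dot\cP-\E\dot\cP)$ is stable.
\end{proof}

\subsection{Uniform integrability}

Choose $K$, independent of $\eps$ and of bounded $\lambda$, such that $\{\|\X_\eps\|\le K,\ |\theta_\eps|\le K\}$ has probability larger than $1/2$. Let $\mathcal A$ be a compact subset of it with $\PP(\mathcal A)\ge1/2$. Define
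\[
\mathsf d(\xi_\eps)=\inf\{\|h\|_{L^2}:\xi_\eps-h\in\mathcal A\}.
\]
Borell's inequality \cite{Bor75} states that $\PP(\mathsf d\ge r)\le e^{-r^2/2}$ for $r\ge0$.

\begin{proposition}\label{prop:UI}
Uniformly in $\eps>0$, for $r\ge0$ and $0<\delta<1$,
\begin{equation}\label{eq:UI}
\E\Big[1_{\mathsf d\ge r}\sum_{\phi\in\cS_\eps}\big(1+\tU(\phi)^2\big)\Big]\le Ce^{-r^2/3},\qquad
\E\big[1_{\mathsf d<r}\#\{\phi\in\cS_\eps:\sigma\le\delta\}\big]\le C_r\delta .
\end{equation}
All elements of $\cS_\eps$ are almost surely non-degenerate. The variables $\max_{\cS_\eps}\sigma^{-1}$ are tight, and the variables $\sum_{\cS_\eps}(1+\tU)$ are uniformly integrable.
\end{proposition}

\begin{proof}
Fix an integer $k\ge0$. Let $\eta$ be the variable of Proposition~\ref{prop:count} for the radius $k+3$, independent of $\xi$. By the Cameron--Martin theorem and the symmetry of $\eta$, the law of $\xi_\eps+\eta$ has density
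\[
\E_\eta\big[\cosh\la\xi_\eps,\eta\ra\,e^{-\|\eta\|_{L^2}^2/2}\big]\ge e^{-1/2}
\]
with respect to that of $\xi_\eps$. Since $\|\eta\|_{L^2}\le1$, every functional $\Xi\ge0$ satisfies
\[
\E\big[\Xi(\xi_\eps);\,k\le\mathsf d(\xi_\eps)<k+1\big]\le e^{1/2}\,\E\big[\E_\eta\Xi(\xi_\eps+\eta);\,k-1\le\mathsf d(\xi_\eps)<k+2\big].
\]
On the last event, write $\xi_\eps=\xi^0+h$ with $\xi^0\in\mathcal A$ and $\|h\|_{L^2}\le k+2$. Use the change of variables built on $\xi^0$. The quantities $\cS_\eps$, $\tU$ and $\sigma$ do not depend on this decomposition. For $\Xi=\sum(1+\tU^2)$, Lemma~\ref{lem:weight} and Proposition~\ref{prop:count} bound the right-hand side by
\[
C\exp\big(C(k+3)^{1.9}-\tfrac12(k-1)_+^2\big).
\]
Summing over $k\ge\lfloor r\rfloor$ gives the first estimate. The second follows in the same way, summing over $k\le r$. Together with Borell's inequality, it implies non-degeneracy and tightness.

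For uniform integrability, split the sum into three parts. The contribution of $\{\mathsf d\ge r\}$ has small mean when $r$ is large. On $\{\mathsf d<r\}$ the weights are bounded, so the solutions with $\sigma\le\delta$ contribute a mean of at most $C_r\delta$. The rest is bounded by Lemma~\ref{lem:separated}.
\end{proof}

\section{Dimensional reduction}

\subsection{The identity on the lattice}\label{sec:lattice}

In this subsection $\eps>0$ is fixed, and constants may depend on it. Let $\mathcal D=\{|x|\le\ell\}\times\T^3_\eps$. Signed sums run over non-degenerate solutions.

\begin{proposition}\label{prop:lattice}
For every bounded measurable $F$,
\[
\E\sum_{\phi\in\cS_\eps}(-1)^{\ind\phi}\Upsilon_\eps(\phi)F(\phi(0))=\int F\,d\nu_\eps .
\]
\end{proposition}

\begin{proof}
We first consider a smooth potential $\cV(s,y)$ that vanishes for $s\ge\ell^2$, and such that $\cV'$ is bounded with all its derivatives. Fix $f:\T^3_\eps\to\R$ and set
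\[
\Theta_t(\phi)=\exp\Big(i\la f,\phi(0)\ra+4\pi(t-1)\int_{\T^3_\eps}\cV(0,\phi(0))+4t\int_{\Lambda_\eps}\dot\cV(\phi)\Big).
\]
Let $I(t)=\E\sum(-1)^{\ind\phi}\Theta_t(\phi)$, where $\phi$ solves $\phi=X-tG\cV'(\phi)$. We claim that $I(1)=I(0)$.

\emph{Step 1: small $t$.} The equation is then a contraction in $L^\infty(\mathcal D)$, and its solution has index zero. Temporarily replace $G$ and the covariance $C$ of $X$ by the smooth kernels $\int_\delta^\infty e^{-\tau\cL}d\tau$ and $\int_\delta^\infty\tau e^{-\tau\cL}d\tau$. The form of the planar heat kernel gives the operator identity
\[
\partial_iC=\tfrac12(Gx_i-x_iG),\qquad i=1,2 .
\]
Let $J=(1+tG\cV'')^{-1}$ be the derivative of $\phi$ with respect to $X$. The operator $\cG=JG$ is symmetric, and $J=1-t\cG\cV''$. Hence
\[
\mathsf K_i:=J(\partial_iC)J^*=\tfrac12(\cG x_i-x_i\cG),
\]
whose kernel vanishes on the diagonal. Differentiating the equation gives $\partial_i\phi=J\partial_iX-2t\cG(x_i\dot\cV')$.

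Let $A$ be smooth with bounded derivatives. We integrate $\partial_iX$ by parts in $\E[A'(\phi(\bx))\,\partial_i\phi(\bx)\,\Theta_t]$. When the derivative falls on $J$, it produces $-t\int\cG(\bx,\bx')\cV'''(\phi(\bx'))\mathsf K_i(\bx',\bx')d\bx'=0$. When it falls on $A'$, it produces $\mathsf K_i(\bx,\bx)=0$. When it falls on $\Theta_t$, it produces $\mathsf K_i\Theta_t'$, where the measure $\Theta'_t=\delta\Theta_t/\delta\phi$ satisfies $x_i\Theta_t'=4tx_i\dot\cV'\Theta_t$. The terms containing $\dot\cV'$ cancel, and we are left with
\[
\partial_i\E\big[A(\phi(\bx))\Theta_t\big]=-\tfrac12x_i\,\E\big[A'(\phi(\bx))(\cG\Theta_t')(\bx)\big].
\]
By rotation invariance, $\mathsf m=\E[\cV(s,\phi(x,z))\Theta_t]$ depends only on $(s,z)$. The last identity gives $4\partial_s\mathsf m=\E[4\dot\cV\Theta_t-\cV'\cG\Theta_t']$. Since $\partial_t\phi=-\cG\cV'$ and $dx=\pi\,ds$,
\[
I'(t)=4\pi\int\mathsf m(0,z)\,dz+4\pi\int\!\!\int_0^\infty\partial_s\mathsf m(s,z)\,ds\,dz=0 .
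\]
As $\delta\to0$, the operator $G$ converges in norm on $L^\infty$, and $X$ converges in law in $C(\mathcal D)$ with uniform Gaussian tails. So $I(t)=I(0)$ for small $t$, without the regularisation.

\emph{Step 2: analytic continuation.} The map $G:L^2(\mathcal D)\to L^2\cap L^\infty$ is compact. We can therefore choose an orthogonal projection $P$ onto a finite-dimensional space $\cF$ of smooth functions supported in $\mathcal D$, such that $G(1-P)$ is as small as we like between these spaces. Let $X^\perp=G(1-P)\xi_\eps$. For $a\in\cF$, solve by contraction
\[
\phi_a=X^\perp+Ga-tG(1-P)\cV'(\phi_a),\qquad\text{and set}\quad\Phi_t(a)=a+tP\cV'(\phi_a).
\]
The solutions of the full equation are the $\phi_a$ with $\Phi_t(a)=P\xi_\eps$. With $\mathsf A=t\cV''G$, we have
\[
1+\mathsf A=\big(1+P\mathsf A(1+(1-P)\mathsf A)^{-1}\big)\big(1+(1-P)\mathsf A\big).
\]
The first factor restricts to $D\Phi_t(a)$ on $\cF$, and $(1-P)\mathsf A$ has spectral radius less than one. So $\phi_a$ is non-degenerate exactly when $D\Phi_t(a)$ is invertible. In that case, comparing Leray--Schauder indices gives $\operatorname{sgn}\det D\Phi_t(a)=(-1)^{\ind\phi_a}$. With $n=\dim\cF$, the area formula yields
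\begin{equation}\label{eq:KR}
I(t)=(2\pi)^{-n/2}\,\E\int_\cF\Theta_t(\phi_a)\det D\Phi_t(a)\,e^{-\la\Phi_t(a),\Phi_t(a)\ra/2}\,da .
\end{equation}

Suppose that $\cV'$ and $\dot\cV'$ are entire in $y$ and bounded on horizontal strips. For large $P$, the contraction then works for complex $|t|<2$, with $|\operatorname{Im}\phi_a|\le1$. The quantities $\Phi_t(a)-a$ and $D\Phi_t$ are bounded. The factor $\Theta_t$ grows at most exponentially in $|a|+\|X^\perp\|_{L^\infty(\mathcal D)}$. So \eqref{eq:KR} is holomorphic in $t$, and $I(1)=I(0)$. A general $\cV$ is approximated by its convolutions with Gaussians in $y$. We pass to the limit in \eqref{eq:KR} at $t=1$, with one fixed $P$, by dominated convergence. This proves the claim.

\emph{Step 3: the quartic potential.} Let $\tau_R$ be smooth and odd, with $0\le\tau_R'\le1$, equal to the identity on $[-R,R]$ and constant on $[R+1,\infty)$. Define $V_R$ by $V_R'(s,y)=V'(s,\tau_R(y))$ and $V_R(s,0)=0$, and set $V_\infty=V$. Since $\dot g\le0$, there are $y_0$ and $M$ such that, for $y_0\le R\le\infty$,
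\[
yV_R'\ge0\ \text{ if }|y|\ge y_0,\qquad V_R\ge-M,\qquad V_R''\ge-M,\qquad\dot V_R\le M .
\]
Let $\mathsf x=\|X\|_{L^\infty(\mathcal D)}$. By the maximum principle, every solution for $V_R$ satisfies $|\phi|\le2\mathsf x+y_0$ on $\mathcal D$. So the signed sums for $V_R$ and $V$ agree when $2\mathsf x+y_0\le R$. The weights are bounded uniformly in $R$. To let $R\to\infty$ in the claim, it is therefore enough to show that the number $n_R$ of solutions satisfies
\begin{equation}\label{eq:nR}
\E[n_R;\,k-1\le\mathsf x<k]\le Ck^Ce^{-k^2/C},\qquad k\ge1,
\end{equation}
uniformly in $y_0\le R\le\infty$.

By Rellich's theorem, we can choose $P$, independently of $R$, with $M\|(1-P)1_{\mathcal D}w\|_{L^2}^2\le\frac12\|w\|_{H^1}^2$. Condition on $X^\perp$. Let $w$ be the difference of two solutions, for values $a,a'$ of $P\xi_\eps$ with $\mathsf x<k$. Testing its equation with $w$ and with $a-a'$ gives
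\[
\tfrac12\|w\|_{H^1}^2\le M|Pw|^2+|a-a'||Pw|,\qquad|a-a'|\le Ck^2\|w\|_{H^1}.
\]
As in \eqref{eq:lip} and \eqref{eq:area}, it follows that $\int n_R1_{\mathsf x<k}\,da\le Ck^C$. For $k\ge2$, the event $\mathsf x\ge k-1$ forces $|a|\ge k/C$ or $\|X^\perp\|_{L^\infty(\mathcal D)}\ge k/C$. The Gaussian density of $a$ and the Gaussian tail of $X^\perp$ give \eqref{eq:nR}.

We have proved the proposition for $F=e^{i\la f,\cdot\ra}$. Both sides are finite signed measures, by \eqref{eq:nR}, so they coincide.
\end{proof}

\subsection{Proofs of the main theorems}\label{sec:proofs}

We recall the ultraviolet stability of $\Phi^4_3$. It goes back to Glimm and Jaffe \cite{GJ73}; for the periodic lattice see Park \cite{Par77} and Ba{\l}aban \cite{Bal83}.

\begin{theorem}\label{thm:UV}
Fix $\mu$. There are polynomials $\mathfrak q_\eps$ of degree at most three, the vacuum energy counterterms, such that $\sup_\eps|\log\cZ_\eps-\mathfrak q_\eps(\lambda)|<\infty$ for every $\lambda>0$.
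\end{theorem}

Set $\tilde\cZ_\eps=e^{-\mathfrak p_\eps(\lambda)}\cZ_\eps$, so that $\Upsilon_\eps=\tU/\tilde\cZ_\eps$. Proposition~\ref{prop:lattice} reads
\begin{equation}\label{eq:unnorm}
\E\sum_{\phi\in\cS_\eps}(-1)^{\ind\phi}\tU(\phi)F(\phi(0))=\tilde\cZ_\eps\int F\,d\nu_\eps .
\end{equation}
Let $\mathcal E_\eps$ be the event that $\cS_\eps$ is not a single solution of index zero. For small $\lambda$, Lemma~\ref{lem:unique} gives $\mathcal E_\eps\subset\{\mathsf d\ge\lambda^{-1.1}\}$. By \eqref{eq:UI},
\begin{equation}\label{eq:bad}
\E\Big[1_{\mathcal E_\eps}\sum_{\phi\in\cS_\eps}(1+\tU(\phi))\Big]\le C\exp(-\lambda^{-2.2}/3).
\end{equation}

\begin{lemma}\label{lem:Z}
For every $\lambda>0$ we have $\inf_\eps\tilde\cZ_\eps>0$. The lower bound is uniform for small $\lambda$.
\end{lemma}

\begin{proof}
Let $\lambda$ be small and take $F=1$ in \eqref{eq:unnorm}. On $\mathcal A$ there is a single solution, of index zero, and its weight is at least $e^{-C}$ by Lemma~\ref{lem:weight}. The negative terms are controlled by \eqref{eq:bad}. So $\tilde\cZ_\eps\ge e^{-C}/4$. By \eqref{eq:UI}, $\tilde\cZ_\eps$ is also bounded above.

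By Theorem~\ref{thm:UV}, $\mathfrak p_\eps(\lambda)-\mathfrak q_\eps(\lambda)$ is therefore bounded in $\eps$ for each small $\lambda$. These are polynomials of degree at most five, so their coefficients are bounded. Applying Theorem~\ref{thm:UV} again shows that $\log\tilde\cZ_\eps$ is bounded for every $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cS$ be the set of distributions $\phi=X_0+v+\psi u$, where $u$ is a non-degenerate solution of the continuum equation built on $\X_0$. Let $\theta_0=\lim\theta_\eps$ and $\tU(\phi)=\exp(\theta_0+4\dot\cJ_0(u))$.

Given a sequence $\eps\to0$, pass to a subsequence along which $\X_\eps$, $X_\eps(0)$ and $\theta_\eps$ converge almost surely. By Proposition~\ref{prop:limit}(1),(3) and \eqref{eq:weight}, each $\phi\in\cS$ is the limit of lattice solutions $\phi_\eps$, with convergence of the index, the trace and $\tU$. Fatou's lemma and \eqref{eq:UI} give $\E\sum_\cS(1+\tU^2)<\infty$. In particular $\cS$ is finite, and $\phi\mapsto\phi_\eps$ is injective for small $\eps$.

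Fix $\delta>0$. By Proposition~\ref{prop:limit}(2), almost surely this map is onto for all sufficiently small $\eps$ with $\min_{\cS_\eps}\sigma>\delta$. Since $\max_{\cS_\eps}\sigma^{-1}$ is tight, it is a bijection with probability tending to one. As $\cS_\eps$ is non-empty, so is $\cS$.

Let $F$ be bounded and continuous. The sum in \eqref{eq:unnorm} converges in probability and is uniformly integrable by Proposition~\ref{prop:UI}. So its expectation converges. Taking $F=1$ shows that $\tilde\cZ_\eps$ has a limit $\tilde\cZ$, which is positive by Lemma~\ref{lem:Z}. We set $\Upsilon=\tU/\tilde\cZ$, and items 1 and 2 follow. Dividing \eqref{eq:unnorm} by $\tilde\cZ_\eps$ and letting $\eps\to0$ gives \eqref{eq:PS} for bounded continuous $F$. Both sides are finite signed measures on $H^{-1}(\T^3)$, so the identity extends to bounded measurable $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
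Let $\mathcal E$ be the event that $\cS$ is not a single solution of index zero. By Theorem~\ref{thm:main}(1), Fatou's lemma, \eqref{eq:bad} and Lemma~\ref{lem:Z},
\[
\E\Big[1_{\mathcal E}\sum_{\phi\in\cS}(1+\Upsilon(\phi))\Big]\le C\exp(-\lambda^{-2.2}/3)\le\tfrac12e^{-1/\lambda^2}
\]
for small $\lambda$. This bounds $\PP(\mathcal E)$. Outside $\mathcal E$, the variable $\Upsilon(\phi)F(\phi(0))$ equals the sum in \eqref{eq:PS}. On $\mathcal E$, the two differ by at most $2\sum_\cS\Upsilon$.
\end{proof}

\appendix
\section{Function spaces}

\subsection{Paraproducts}\label{app:para}

Let $\vartheta\in C_c^\infty([0,4))$ equal $1$ on $[0,1]$. Set $S_j=\vartheta(-4^{-j}\Delta)$ for $j\ge0$ and $S_j=0$ for $j<0$. Define
\[
\Delta_j=S_j-S_{j-1},\qquad f_1\prec f_2=\sum_jS_{j-3}f_1\,\Delta_jf_2,\qquad f_1\circ f_2=\sum_{|i-j|\le2}\Delta_if_1\,\Delta_jf_2 .
\]

\begin{lemma}\label{lem:para}
Let $f_i\in\cC^{\beta_i}$. The following operations are bounded uniformly in $\eps$ and preserve convergence.
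\begin{enumerate}
\item $Gf_1\in\cC^{\beta_1+2}$ and $\nabla f_1\in\cC^{\beta_1-1}$. For $0<\beta_1<1$, $\cC^{\beta_1}$ is the weighted H\"older space.
\item $f_1\prec f_2\in\cC^{\beta_2+(\beta_1\wedge0)}$ if $\beta_1\neq0$, and $f_1\prec f_2\in\cC^{\beta_2}$ if $f_1$ is bounded. If $\beta_1+\beta_2>0$, then $f_1\circ f_2\in\cC^{\beta_1+\beta_2}$.
\item If $0<\beta_1<1$ and $\beta_2+\beta_3<0<\beta_1+\beta_2+\beta_3$, then $(f_1\prec f_2)\circ f_3-f_1(f_2\circ f_3)\in\cC^{\beta_1+\beta_2+\beta_3}$.
\item If $0<\beta_1<1$, then $\cL(f_1\prec f_2)-f_1\prec\cL f_2\in\cC^{\beta_1+\beta_2-2}$. For $a\in C_c^\infty(\R^2)$, the terms $a(f_1\prec f_2)$, $(af_1)\prec f_2$ and $f_1\prec(af_2)$ differ by elements of $\cC^{\beta_1+\beta_2}$.
\item If $-0.51<\beta_1<0$, then $[f_1]\lesssim\|f_1\|_{\cC^{\beta_1}}$, and convergence in $\cC^{\beta_1}$ implies convergence for $[\,\cdot\,]$.
\end{enumerate}
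\end{lemma}

\begin{proof}
Items 1--4 are the standard estimates of \cite{Bon81}, \cite[Chapter 2]{BCD11} and \cite[Section 2]{GIP15}; see \cite{MP19} for lattices and weights. Their proofs use the following three facts, which hold on $\Lambda_\eps$ uniformly in $\eps$.

First, the square root of the symbol of $-\Delta$ is subadditive, so products have the usual spectral supports. Second, a smooth compactly supported function of $4^{-j}\Delta$ has a kernel $\mathsf k$ with
\[
\int\la x\ra^m\big((1+2^j|\bx|)|\mathsf k(\bx)|+2^{-j}|\nabla\mathsf k(\bx)|\big)d\bx\lesssim_m1 .
\]
This follows by integration by parts, the symbol being smooth and periodic in the lattice frequencies. Third, $\Delta(f_1f_2)-f_1\Delta f_2-f_2\Delta f_1$ is a sum of products of first derivatives and difference quotients. Each block of each expression is a uniformly summable series of terms that involve finitely many blocks of the $f_i$. So convergence is preserved.

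For item 5, let $Q$ be a box of level $j$. Translating $1_Q/|Q|$ by $\bx$ changes it by $O(2^j|\bx|)$ in $L^1$. Hence $|(\Delta_if_1)_Q|\lesssim2^{-i\beta_1}\min(1,2^{j-i})$. Summing over $i$ gives $\|\Pi_jf_1\|_\infty\lesssim2^{-j\beta_1}$, and each average converges by dominated convergence.
\end{proof}

\subsection{Dyadic norms}

The Poincar\'e and Sobolev inequalities of dimension five hold on boxes uniformly in $\eps$, by multilinear interpolation in $z$. In particular $\|f-\Pi_jf\|_q\lesssim2^{-j}\|\nabla f\|_q$. If $[Z]<\infty$, we define
\[
\la Z,f\ra=\int\Pi_0Z\,\Pi_0f+\sum_{j\ge0}\int\Pi_{j+1}Z\,(\Pi_{j+1}f-\Pi_jf).
\]
For bounded $Z$, this is $\int_{Q_0}Zf$.

\begin{lemma}\label{lem:dyadic}
The following statements hold.
\begin{enumerate}
\item If $\frac1q\ge\frac{1-\alpha}{q_0}+\frac\alpha{q_1}$, then $\|f\|_{\alpha,q}\lesssim\|f\|_{q_0}^{1-\alpha}\|f\|_{W^{1,q_1}}^\alpha$.
\item One has
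\begin{equation}\label{eq:pair}
|\la Z,f\ra|\lesssim[Z]\|f\|_{\alpha,1}\lesssim[Z]\|f\|_1^{1-\alpha}\|f\|_{W^{1,1}}^\alpha .
\end{equation}
\item $|\la Z,u_1u_2\zeta\ra|\lesssim[Z]\|u_1\|_\cB\|u_2\|_\cB\|\zeta\|_\cT$, and $\|1_{Q_0}u\|_\cT\lesssim\|u\|_\cB$.
\item Let $U^*=\sup_j|\Pi_jU|$ and $\sM[U]=1+(U^*)^2+\sum_j2^{0.51j}|U-\Pi_jU|$. Then
\begin{gather*}
\|\sM[U]\|_p\lesssim1+\|U\|_6^2+\|U\|_{\alpha,p},\\
|\la Z,Uw^2\ra|\lesssim[Z]\Big(\|\sM[U]w^2\|_1+\|\nabla w\|_2\|\sM[U]w^2\|_1^{1/2}\Big).
\end{gather*}
Moreover $|\la Z,Uw^2\ra|\lesssim[Z]\|U\|_\cB\|w\|_{H^1}^2$.
\item The union over $\eps\ge0$ of the sets $\{\|u\|_{H^1(\Lambda_\eps)}+\|u\|_{20/3}\le1\}$ is precompact in $\cB$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item 1 follows from the H\"older and Poincar\'e inequalities. The definition of the pairing gives
\begin{equation}\label{eq:pair2}
|\la Z,f\ra|\lesssim[Z]\Big(\|f\|_1+\sum_j2^{0.51j}\|f-\Pi_jf\|_1\Big),
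\end{equation}
which implies item 2. Note also that $\|f-\Pi_jf\|_1\le2\|f-f_j\|_1$ for any $f_j$ in the range of $\Pi_j$.

For item 3, take $f_j=\Pi_ju_1\,\Pi_ju_2\,\Pi_j\zeta$. H\"older's inequality applies because $\frac4{11}+\frac16+\frac5{11}<1$ and $\frac16+\frac16+\frac23=1$.

In item 4, the bound on $\sM[U]$ is Doob's inequality. For the second bound take $f=Uw^2$ and $f_j=\Pi_jU(\Pi_jw)^2$. Since $\|\Pi_jU\,\Pi_jw\|_2\le\|U^*w\|_2$,
\[
\|f-f_j\|_1\lesssim\|(U-\Pi_jU)w^2\|_1+2^{-j}\|\nabla w\|_2\|U^*w\|_2 ,
\]
and we use \eqref{eq:pair2}. The last bound follows from Sobolev's inequality when $\|U\|_\cB=1$, and in general by homogeneity.

For item 5, interpolation between $L^2$ and $L^{20/3}$ gives $\|u-\Pi_ju\|_p\lesssim2^{-0.53j}$. It also gives $\|u-\Pi_ju\|_6\to0$ uniformly. So the finite-rank operators $\Pi_j$ approximate the set uniformly in $\cB$.
\end{proof}

\begin{thebibliography}{MWX17}\small

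\bibitem[AIM76]{AIM76} A.~Aharony, Y.~Imry, S.-K.~Ma. \emph{Lowering of dimensionality in phase transitions with random fields.} Phys. Rev. Lett. \textbf{37} (1976).

\bibitem[ADG20]{ADG20} S.~Albeverio, F.~C.~De Vecchi, M.~Gubinelli. \emph{Elliptic stochastic quantization.} Ann. Probab. \textbf{48} (2020). arXiv:1812.04422.

\bibitem[ADG21]{ADG21} S.~Albeverio, F.~C.~De Vecchi, M.~Gubinelli. \emph{The elliptic stochastic quantization of some two dimensional Euclidean QFTs.} Ann. Inst. H. Poincar\'e Probab. Stat. \textbf{57} (2021). arXiv:1906.11187.

\bibitem[BCD11]{BCD11} H.~Bahouri, J.-Y.~Chemin, R.~Danchin. \emph{Fourier analysis and nonlinear partial differential equations.} Springer (2011).

\bibitem[Bal83]{Bal83} T.~Ba{\l}aban. \emph{Ultraviolet stability in field theory. The $\phi^4_3$ model.} In: Scaling and self-similarity in physics, Birkh\"auser (1983).

\bibitem[BD21]{BD21} N.~Barashkov, F.~C.~De Vecchi. \emph{Elliptic stochastic quantization of Sinh-Gordon QFT.} arXiv:2108.12664.

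\bibitem[BS67]{BS67} M.~Sh.~Birman, M.~Z.~Solomyak. \emph{Piecewise polynomial approximations of functions of the classes $W^\alpha_p$.} Mat. Sb. \textbf{73} (1967).

\bibitem[Bon81]{Bon81} J.-M.~Bony. \emph{Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires.} Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{14} (1981).

\bibitem[Bor75]{Bor75} C.~Borell. \emph{The Brunn--Minkowski inequality in Gauss space.} Invent. Math. \textbf{30} (1975).

\bibitem[BK88]{BK88} J.~Bricmont, A.~Kupiainen. \emph{Phase transition in the 3d random field Ising model.} Comm. Math. Phys. \textbf{116} (1988).

\bibitem[BI03]{BI03} D.~C.~Brydges, J.~Z.~Imbrie. \emph{Branched polymers and dimensional reduction.} Ann. of Math. \textbf{158} (2003).

\bibitem[CLL13]{CLL13} T.~Cass, C.~Litterer, T.~Lyons. \emph{Integrability and tail estimates for Gaussian rough differential equations.} Ann. Probab. \textbf{41} (2013).

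\bibitem[CC18]{CC18} R.~Catellier, K.~Chouk. \emph{Paracontrolled distributions and the 3-dimensional stochastic quantization equation.} Ann. Probab. \textbf{46} (2018).

\bibitem[FMM26]{FMM26} L.~Ferdinand, S.~Mackowiak, A.~Minguella. \emph{Stochastic PDE construction of some non-local or non-translation-invariant Anderson operators in the full subcritical regime.} arXiv preprint (2026).

\bibitem[GJ73]{GJ73} J.~Glimm, A.~Jaffe. \emph{Positivity of the $\phi^4_3$ Hamiltonian.} Fortschr. Phys. \textbf{21} (1973).

\bibitem[GH19]{GH19} M.~Gubinelli, M.~Hofmanov\'a. \emph{Global solutions to elliptic and parabolic $\Phi^4$ models in Euclidean space.} Comm. Math. Phys. \textbf{368} (2019). arXiv:1804.11253.

\bibitem[GIP15]{GIP15} M.~Gubinelli, P.~Imkeller, N.~Perkowski. \emph{Paracontrolled distributions and singular PDEs.} Forum Math. Pi \textbf{3} (2015).

\bibitem[HL15]{HL15} M.~Hairer, C.~Labb\'e. \emph{A simple construction of the continuum parabolic Anderson model on $\R^2$.} Electron. Commun. Probab. \textbf{20} (2015).

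\bibitem[Imb85]{Imb85} J.~Z.~Imbrie. \emph{The ground state of the three-dimensional random-field Ising model.} Comm. Math. Phys. \textbf{98} (1985).

\bibitem[JP23]{JP23} A.~Jagannath, N.~Perkowski. \emph{A simple construction of the dynamical $\Phi^4_3$ model.} Trans. Amer. Math. Soc. \textbf{376} (2023).

\bibitem[KLP84]{KLP84} A.~Klein, L.~J.~Landau, J.~F.~Perez. \emph{Supersymmetry and the Parisi--Sourlas dimensional reduction: a rigorous proof.} Comm. Math. Phys. \textbf{94} (1984).

\bibitem[MP19]{MP19} J.~Martin, N.~Perkowski. \emph{Paracontrolled distributions on Bravais lattices and weak universality of the 2d parabolic Anderson model.} Ann. Inst. H. Poincar\'e Probab. Stat. \textbf{55} (2019).

\bibitem[MWX17]{MWX17} J.-C.~Mourrat, H.~Weber, W.~Xu. \emph{Construction of $\Phi^4_3$ diagrams for pedestrians.} In: From particle systems to partial differential equations, Springer (2017).

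\bibitem[PS79]{PS79} G.~Parisi, N.~Sourlas. \emph{Random magnetic fields, supersymmetry, and negative dimensions.} Phys. Rev. Lett. \textbf{43} (1979).

\bibitem[PS82]{PS82} G.~Parisi, N.~Sourlas. \emph{Supersymmetric field theories and stochastic differential equations.} Nucl. Phys. B \textbf{206} (1982).

\bibitem[Par77]{Par77} Y.~M.~Park. \emph{Convergence of lattice approximations and infinite volume limit in the $(\lambda\phi^4-\sigma\phi^2-\mu\phi)_3$ field theory.} J. Math. Phys. \textbf{18} (1977).

\end{thebibliography}
\end{document}
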